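# Lindqvist's problem on the concavity exponent of the Dirichlet ground state

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\alpha(\Omega)$ be the supremum of the exponents $\alpha$ for which $u^\alpha$ is concave, where $u$ is the first Dirichlet eigenfunction of a bounded convex domain $\Omega\subset\mathbb R^n$. Lindqvist asked whether balls maximize $\alpha$. We prove that discs are the only maximizers in the plane, also for the $q$-Laplacian, and that balls are strict local maximizers in every dimension. In all sufficiently high dimensions, however, the answer is no. We also prove that $\alpha(\Omega)>0$ for every bounded convex domain.

## 1. Introduction

Let $\Omega\subset\mathbb R^n$ be bounded, open and convex, with diameter $D$. Let $u>0$ be its ground state:
$$-\Delta u=\lambda u\ \text{ in }\Omega,\qquad u=0\ \text{ on }\partial\Omega,\qquad \max u=1 .$$
The *concavity exponent* of $\Omega$ is
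$$\alpha(\Omega)=\sup\{\alpha>0:\ u^\alpha\text{ is concave}\},\qquad \sup\emptyset=0 .$$
It is invariant under similarities. Lindqvist [L] asked whether the ball $B^n$ maximizes it. We follow the formulation of Henrot, Nitsch, Salani and Trombetti [HNST, §1], who record the question as open.

### Previous results

For the torsion function, the analogous exponent is maximized by balls and by many other domains [HNST]. For capacitary potentials, optimal concavity characterizes balls [Sa]. Ground states of balls are power concave [L, IST2]. I know of no earlier answer to Lindqvist's question in any dimension $n\ge2$.

For a general convex domain, Brascamp and Lieb [BL] proved that $\log u$ is concave, and Andrews and Clutterbuck [AC] proved strong log-concavity. Answering a question from [IST1], Crasta and Fragalà [CF] showed that $(-\log\kappa u)^{1/2}$ is convex for small $\kappa$. Qin, Sun and Wang [QSW] showed that $(-\log\kappa u)^\theta$ is convex for each $\theta\in(0,1/2]$, provided $-\log\kappa$ exceeds a threshold growing like $4^{1/\theta}$. None of these properties implies $\alpha(\Omega)>0$ on an arbitrary convex domain.

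### New results

**Theorem A.** *Every bounded convex $\Omega\subset\mathbb R^2$ satisfies $\alpha(\Omega)\le\alpha(B^2)$, with equality only for discs. The same holds for the concavity exponent of the first Dirichlet eigenfunction of the $q$-Laplacian, for every $1<q<\infty$.*

For the Laplacian, $\alpha(B^2)\approx0.946$.

**Theorem B.** *Let $n\ge2$. If a convex domain $\Omega$ is sufficiently close to $B^n$ in Hausdorff distance and is not a ball, then $\alpha(\Omega)<\alpha(B^n)$.*

**Theorem C.** *We have $n\,\alpha(B^n)\to8$. There are $\eta_0>0$ and $n_0$ such that, for every $n\ge n_0$, some bounded convex $\Omega_n\subset\mathbb R^n$ satisfies*
$$\alpha(\Omega_n)\ge(1+\eta_0)\,\alpha(B^n).$$

**Theorem D.** *Every bounded convex $\Omega\subset\mathbb R^n$ satisfies*
$$\frac1{\alpha(\Omega)}\le\frac{2K^2}{\pi^2}+9\pi K,\qquad K=D\sqrt\lambda .$$

Theorem D implies that $(-\log\kappa u)^\theta$ is convex for all $\theta\in(0,1]$ simultaneously, with one $\kappa$ independent of $\theta$. Some dependence on $\Omega$ is necessary. In a sector of angle $\varphi$, the ground state vanishes to order $\pi/\varphi$ at the vertex, so $\alpha\le\varphi/\pi$.

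Thus Lindqvist's question has a positive answer in the plane and a negative answer in general. We do not compute $n_0$, and we do not decide global optimality for $3\le n<n_0$.

### Method

The starting point is the key idea of [QSW], which originates in [CF]. By comparing points with equal gradient, they deduce from strong log-concavity that a stronger concavity can fail only where the gradient is large. There the equation has a favourable structure.

Theorem D follows from an infinitesimal form of this argument. For Theorems A and B we compare points with equal gradient in two different domains, $\Omega$ and a ball. This produces a $P$-function in the tradition of Payne and Philippin (see [Sp]). For Theorem C we construct a Schrödinger ground state with convex potential and lift it to a thin convex domain. The link between thin domains and Schrödinger operators is well known (see [GJ]); here we realize it by exact solutions.

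## 2. Preliminaries

For a smooth function $F$ with positive definite Hessian, put
$$N[F]=\langle(\nabla^2F)^{-1}\nabla F,\nabla F\rangle .$$
At each point, for $M>0$,
$$N[F]\le M\iff M\nabla^2F\ge\nabla F\otimes\nabla F\iff\nabla^2e^{-F/M}\le0. \tag{2.1}$$
Also $N[tF]=tN[F]$ for $t>0$, and $N$ is additive on sums of functions of separate variables.

Translate $\Omega$ so that $u(0)=1$, and write $v=-\log u$, $p=\nabla v$, $H=\nabla^2v$. The function $v$ is real-analytic, tends to $\infty$ at $\partial\Omega$, and satisfies
$$\operatorname{tr}H=\lambda+|p|^2. \tag{2.2}$$
By [AC, Theorem 1.5], which extends to all bounded convex domains by approximation,
$$\Big\langle\nabla v(y)-\nabla v(x),\frac{y-x}{|y-x|}\Big\rangle\ge\frac{2\pi}D\tan\frac{\pi|y-x|}{2D}.$$
Hence $H\ge(\pi^2/D^2)I$. With $N=N[v]$, this and convexity give
$$|p|^2\ge\frac{\pi^2}{D^2}N,\qquad |p|\ge\frac vD. \tag{2.3}$$
In particular $\nabla v$ is a proper injective local diffeomorphism, so it is a diffeomorphism onto $\mathbb R^n$. By (2.1),
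$$1/\alpha(\Omega)=\sup_\Omega N .$$
So $1/\alpha$ is additive under Cartesian products, and it equals $1$ for an interval.

Finally, let $\mathcal L=\Delta-2p\cdot\nabla$. From (2.2) and its derivatives,
$$\mathcal Lv=\lambda-|p|^2,\qquad\mathcal Lp=0,\qquad\mathcal LH=2H^2. \tag{2.4}$$

## 3. Every ground state is power concave

**Lemma 3.1.** *On $\Omega\setminus\{0\}$, the function $\gamma=1/N$ satisfies $\mathcal L\gamma\le6\lambda\gamma^2$.*

*Proof.* Let $\xi=H^{-1}p$, $H_k=\partial_kH$ and $\zeta_k=e_k+\partial_k\xi$. Differentiating $H\xi=p$ and $N=\langle p,\xi\rangle$ gives
$$H_k\xi=H(2e_k-\zeta_k),\qquad \partial_kN=\langle H\xi,\zeta_k\rangle=2p_k-\langle H_k\xi,\xi\rangle .$$
Since $\sum_k\langle H_k\xi,e_k\rangle=\xi\cdot\nabla\Delta v=2|p|^2$, the first identity gives $\sum_k\langle H\zeta_k,e_k\rangle=2\lambda$. Using (2.4),
$$\begin{aligned}\mathcal LN&=2\Delta v-4|p|^2-2|H\xi|^2-2\sum_k\langle H(2e_k-\zeta_k),\zeta_k-e_k\rangle\\&=2\sum_k\langle H\zeta_k,\zeta_k\rangle-6\lambda .\end{aligned}$$
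By Cauchy–Schwarz, $(\partial_kN)^2\le N\langle H\zeta_k,\zeta_k\rangle$. Thus $\mathcal LN\ge2|\nabla N|^2/N-6\lambda$, which is equivalent to the claim. ∎

*Proof of Theorem D.* For $t\ge0$ let
$$h(t)=\frac{2K^2}{\pi^2}+18K\arctan\frac tK,\qquad g=\frac1h .$$
Since $h$ is positive and concave, $g$ is convex. It suffices to prove $\gamma\ge g(v)$.

If this fails, then $\gamma-g(v)+\varepsilon v$ is negative somewhere for a small $\varepsilon>0$. This function tends to $+\infty$ at $0$ and at $\partial\Omega$, so it has a negative interior minimum. At that point $N>h(v)\ge2K^2/\pi^2$. Hence (2.3) gives $|p|^2\ge\max(2\lambda,v^2/D^2)$, and
$$|p|^2-\lambda\ge\tfrac23\lambda+\tfrac13\Big(\frac{v^2}{D^2}-\lambda\Big)=\frac{6\lambda}{h'(v)} .$$
Therefore, at this point,
$$\mathcal L(g(v))\ge g^2h'\,(|p|^2-\lambda)\ge6\lambda g^2>6\lambda\gamma^2\ge\mathcal L\gamma,\qquad\mathcal Lv<0 .$$
So $\mathcal L(\gamma-g(v)+\varepsilon v)<0$ at an interior minimum, which is impossible. ∎

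For $b>0$, the function $(b+v)^\theta$ is convex exactly when $(1-\theta)N\le b+v$. Taking $b=-\log\kappa\ge1/\alpha(\Omega)$ gives the consequence stated in the introduction.

## 4. Comparison with the ball at equal gradients

### 4.1. The comparison function

Let $n\ge2$, and let $B$ be the ball centred at $0$ with the same first eigenvalue as $\Omega$. Write $v_B=-\log u_B$, and let $P(\rho)$ be its radial derivative. Then $P$ increases from $0$ to $\infty$, and
$$\frac1{N[v_B]}=\frac{P'}{P^2}=1+\frac\lambda{P^2}-\frac{n-1}{\rho P}.$$
This tends to $\infty$ at the centre and to $1$ from below at $\partial B$. It therefore attains its infimum $\alpha(B)$ at an interior radius $\rho_*$. Put $r_*=P(\rho_*)$.

For $p\in\mathbb R^n$, let $y(p)=(\nabla v_B)^{-1}(p)$ and
$$Z(p)=v_B(y(p)),\qquad H_0(p)=\nabla^2v_B(y(p)),\qquad a(p)=P'(|y(p)|)>0 .$$
Then $H_0p=ap$ and $\nabla Z=p/a$. Moreover $a=\alpha(B)r_*^2$ when $|p|=r_*$.

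Evaluating these functions at $p=\nabla v(x)$, define on $\Omega$
$$\phi=v-Z(p),\qquad E=H-H_0(p).$$
By (2.2) and the chain rule,
$$\operatorname{tr}E=0,\qquad\nabla\phi=p-\frac{Hp}a=-\frac{Ep}a. \tag{4.1}$$

Call a matrix field *radial* if it has the form $c_1(|p|^2)I+c_2(|p|^2)\,p\otimes p$ with smooth $c_1,c_2$. Radial fields form a commutative algebra containing $H_0$, $H_0^{-1}$ and $Z''=\nabla_p^2Z$. For a radial field $S$,
$$\operatorname{tr}(SE)=c_2\langle Ep,p\rangle=-ac_2\,p\cdot\nabla\phi. \tag{4.2}$$
By (2.4), $\mathcal L\phi=\lambda-|p|^2-\operatorname{tr}(Z''H^2)$. The same formula on $B$, where $\phi\equiv0$, gives $\lambda-|p|^2=\operatorname{tr}(Z''H_0^2)$. Subtracting and applying (4.2) to $S=Z''H_0$, we obtain
$$\Delta\phi=\beta(|p|^2)\,p\cdot\nabla\phi-\operatorname{tr}(Z''E^2), \tag{4.3}$$
with a smooth function $\beta$ depending only on $B$.

Let $G=\{x\in\Omega:|p(x)|<r_*\}$. By (2.3), $\overline G$ is a compact subset of $\Omega$.

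**Lemma 4.1.** *If $\alpha(\Omega)\ge\alpha(B)$, then $\partial G$ is smooth and the outward normal derivative of $\phi$ is nonpositive on $\partial G$.*

*Proof.* Where $|p|=r_*$, we have $\langle Hp,p\rangle\ge\alpha(B)r_*^4=ar_*^2$. So $Hp=\frac12\nabla|p|^2$ is a nonzero outward normal. By (4.1),
$$\langle\nabla\phi,Hp\rangle=\langle Hp,p\rangle-\frac{|Hp|^2}a\le\langle Hp,p\rangle-\frac{\langle Hp,p\rangle^2}{ar_*^2}\le0.\qquad∎$$

**Lemma 4.2.** *If $E=0$ on a nonempty open set, then $\Omega=B$.*

*Proof.* By analyticity, $E=0$ on the connected set $\Omega\setminus\{0\}$. There the map $x\mapsto y(\nabla v(x))$ has Jacobian $H_0^{-1}H=I$. It is continuous on $\Omega$ and fixes $0$, so it is the identity. Thus $\Omega\subset B$ and $v=v_B$ on $\Omega$. Since $v\to\infty$ at $\partial\Omega$, we get $\Omega=B$. ∎

### 4.2. Proof of Theorem A for the Laplacian

Let $n=2$ and suppose $\alpha(\Omega)\ge\alpha(B)$. We show that $\Omega=B$.

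A traceless symmetric $2\times2$ matrix satisfies $|E|\,|p|=\sqrt2\,|Ep|$. By (4.1), $|E|\le C|\nabla\phi|$ locally in $\Omega\setminus\{0\}$. So (4.3) takes the form
$$\Delta\phi+\mathbf b\cdot\nabla\phi=0,\qquad \mathbf b\in L^\infty_{\rm loc}(\Omega\setminus\{0\}).$$

Suppose first that $\max_{\overline G}\phi$ is attained at a point other than $0$. By Hopf's lemma and Lemma 4.1, it is then attained in $G\setminus\{0\}$. By the strong maximum principle, $\phi$ is constant on an open set. There $E=0$, and Lemma 4.2 gives $\Omega=B$.

Otherwise $\phi<\phi(0)=0$ on $\overline G\setminus\{0\}$. Let $R(x)$ be the radius at which $v_B$ takes the value $v(x)$. Since $Z$ is strictly increasing in $|p|$, the inequality $v<Z(p)$ says that $P(R)<|p|$. Equivalently, $|\nabla R|>1$.

For $x\ne0$ near $0$, the steepest descent curve of $v$ from $x$ stays in $G$ and converges to $0$. Integrating along it gives $R(x)>|x|$. Hence
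$$u<u_B\ \text{ in a punctured neighbourhood of }0,\qquad u(0)=u_B(0). \tag{4.4}$$
This contradicts the maximum principle for the equation $\operatorname{div}(u_B^2\nabla(u/u_B))=0$. ∎

### 4.3. Proof of Theorem A for the $q$-Laplacian

Now let $-\Delta_qu=\lambda u^{q-1}$ in $\Omega\subset\mathbb R^2$, and keep the same notation. By standard regularity theory, $u\in C^1(\Omega)\cap C(\overline\Omega)$, and $u$ is analytic where $\nabla u\neq0$. There
$$\operatorname{tr}(A(p)H)=\lambda|p|^{2-q}+(q-1)|p|^2,\qquad A(p)=I+(q-2)\frac{p\otimes p}{|p|^2}. \tag{4.5}$$

We use two results of Borrelli, Mosconi and Squassina [BMS, Theorem 1.1 and Lemma 2.1], specialized to this equation.

1. A quasi-concave first eigenfunction on a bounded convex planar domain has exactly one maximum point.
2. If two solutions are positive on a closed disc and ordered on its boundary, then they are ordered inside.

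On $B$, the function $z=P^{q-1}$ satisfies $z'+z/\rho=\lambda+(q-1)z^{q/(q-1)}$ and $z'(0+)=\lambda/2$. At a first zero of $z'$ we would have $z''=z/\rho^2>0$, which is impossible. So $P'>0$ and $P$ increases from $0$ to $\infty$. Moreover,
$$\frac{P'}{P^2}=\frac{z'}{(q-1)P^q}=1+\frac1{q-1}\Big(\frac\lambda{P^q}-\frac1{\rho P}\Big).$$
As before, this attains its infimum $\alpha(B)>0$ at an interior radius.

Suppose $\alpha(\Omega)\ge\alpha(B)$. Then $v$ is convex, so $|p|\ge v/D$, and by the first result its only critical point is $0$. Define $r_*,\phi,E,G$ as before. The function $\phi$ is continuous on $\Omega$ and analytic away from $0$. The formula $\nabla\phi=-Ep/a$ and Lemmas 4.1 and 4.2 hold with the same proofs.

Equation (4.5) gives $\operatorname{tr}(AE)=0$. In the plane this determines the entry of $E$ in the direction $p^\perp$ from $\langle Ep,p\rangle$. Hence $|E|\le C|\nabla\phi|$ locally away from $0$.

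The third derivatives of $v$ enter $\operatorname{tr}(A\nabla^2\phi)$ only through $\operatorname{tr}(A\,\partial_kH)$, and differentiating (4.5) eliminates them. So $\operatorname{tr}(A\nabla^2\phi)=\Gamma(p,H)$, where $\Gamma$ is smooth for $p\neq0$ and depends only on $q$ and $\lambda$. Taking $\Omega=B$ shows that $\Gamma(p,H_0(p))=0$. Therefore
$$|\operatorname{tr}(A\nabla^2\phi)|\le C|E|\le C'|\nabla\phi|$$
locally away from $0$.

The argument of §4.2 now gives either $\Omega=B$ or (4.4). In the latter case, $u\le tu_B$ on a small circle about $0$ for some $t<1$. The second result then gives $u(0)\le t$, a contradiction. ∎

## 5. Local optimality in every dimension

**Lemma 5.1.** *Let $g$ be smooth on a closed ball $\mathbb B\subset\mathbb R^n$ centred at $0$, with variable $p$. Then, in $L^2(\mathbb B)$,*
$$\|\nabla^2g\|\le C(\mathbb B)\big(\|\Delta g\|+\|(\nabla^2g)p\|\big).$$

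*Proof.* We may take the unit ball. The solution of $\Delta g_1=\Delta g$ with zero boundary values satisfies $\|\nabla^2g_1\|\le C\|\Delta g\|$. After subtracting it, we may assume that $g$ is harmonic.

Write $\partial_ig=\sum_jY_j$, with $Y_j$ a homogeneous harmonic polynomial of degree $j$. By orthogonality and Green's formula,
$$\|\nabla\partial_ig\|^2=\sum_jj(2j+n)\|Y_j\|^2\le(n+2)\sum_jj^2\|Y_j\|^2=(n+2)\|p\cdot\nabla\partial_ig\|^2 .$$
Now sum over $i$. ∎

*Proof of Theorem B.* Let $\Omega_k\to B$ be convex domains with $\alpha(\Omega_k)\ge\alpha(B)$. We show that $\Omega_k$ is a ball for large $k$.

The eigenvalues converge, and the ground states converge uniformly and in $C^\infty_{\rm loc}(B)$. After similarities tending to the identity, $\lambda(\Omega_k)=\lambda(B)$ and $u_k(0)=1$. By (2.3), $v_k\le r_*D_k$ on $G_k$, so the sets $G_k$ eventually lie in a fixed compact subset of $B$. Hence
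$$\delta_k:=\sup_{G_k}(|\phi_k|+|E_k|)\to0 .$$
We drop the index $k$. All constants below are independent of it.

Choose a function $b$ of $|p|^2$ with $2ab'=\beta$, and put $\varrho=e^{-b(|p|^2)}$. By (4.1), $\nabla\log\varrho=-\beta p+\beta\nabla\phi$. So (4.3) gives
$$\operatorname{div}(\varrho\nabla\phi)=\varrho\big(\beta|\nabla\phi|^2-\operatorname{tr}(Z''E^2)\big)\ge-C|E|^2\quad\text{in }G .$$
Multiply by $\phi+\delta\in[0,2\delta]$ and integrate by parts. The boundary term is nonpositive by Lemma 4.1. Therefore
$$\int_G|Ep|^2\le C\int_G\varrho|\nabla\phi|^2\le C\delta\int_G|E|^2. \tag{5.1}$$

Let $g=v^*-v_B^*$ be the difference of the Legendre transforms, on $\mathbb B=\{|p|\le r_*\}$. Then
$$\nabla^2g=H^{-1}-H_0^{-1}=-H^{-1}EH_0^{-1}.$$
Thus $|E|\le C|\nabla^2g|$ and $|(\nabla^2g)p|\le C|Ep|$. By (4.2),
$$|\Delta g|\le|\operatorname{tr}(H_0^{-2}E)|+C|E|^2\le C|Ep|+C\delta|E| .$$
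The Jacobian of $x\mapsto p$ is bounded above and below on $G$. So Lemma 5.1 and (5.1) give
$$\int_G|E|^2\le C(\delta+\delta^2)\int_G|E|^2 .$$
For small $\delta$ this forces $E=0$ on $G$, and Lemma 4.2 gives $\Omega=B$. ∎

## 6. The ball is not optimal in high dimensions

### 6.1. Balls of large dimension

Write the ground state of the unit ball in $\mathbb R^m$ as $e^{-mw_m(s)}$, where $s=|x|^2$, and let $\lambda_m$ be its eigenvalue. Put $c=\sqrt{1-s}$, and define $w$ by
$$w(0)=0,\qquad w'(s)=\frac1{4(1+c)} .$$
Note that $w'+2sw''=w'/c$.

**Lemma 6.1.** *The function $w_m'$ has positive Taylor coefficients and a simple pole at $s=1$. As $m\to\infty$, $w_m\to w$ locally uniformly in the complex unit disc, and*
$$N[w_m(|x|^2)]\to\tfrac12c(1-c)\quad\text{uniformly for }s\in[0,1).$$
*In particular $m\,\alpha(B^m)\to8$.*

*Proof.* Let $j_k$ be the positive zeros of $J_{m/2-1}$. The product formula for Bessel functions gives
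$$w_m'(s)=\frac1m\sum_{k\ge1}\frac1{j_k^2/j_1^2-s}. \tag{6.1}$$
This proves the first assertion. Equation (2.2) reads
$$2w_m'+\frac4msw_m''=\frac{\lambda_m}{m^2}+4s\,w_m'^2 .$$
So the Taylor coefficients $b_k$ of $w_m'$ satisfy
$$b_0=\frac{\lambda_m}{2m^2},\qquad b_k=\frac2{1+2k/m}\sum_{i+j=k-1}b_ib_j .$$
Since $j_1\sim m/2$, we have $b_0\to1/8$. Comparison with the Catalan recursion gives $b_k\le b_0(8b_0)^k$. Hence $w_m'$ converges locally uniformly in $|s|<1$ to the analytic solution of $2w'=\frac14+4sw'^2$, which is the function defined above.

It follows that, locally uniformly on $[0,1)$,
$$N[w_m(|x|^2)]=\frac{2s\,w_m'^2}{w_m'+2sw_m''}\to\tfrac12c(1-c).$$
The left side is at most $w_m'^2/w_m''$. By (6.1) and Cauchy–Schwarz, $2w_m''^2\le w_m'w_m'''$, so this upper bound is nonincreasing in $s$. It converges pointwise to $c/2$, which tends to $0$ as $s\to1$. The convergence is therefore uniform on $[0,1)$. Finally, $\max\frac12c(1-c)=\frac18$. ∎

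### 6.2. A Schrödinger ground state that beats the ball

For a smooth function $F$ put $V=|\nabla F|^2-\Delta F$, so that $(-\Delta+V)e^{-F}=0$.

**Proposition 6.2.** *There is $\eta\in(0,1/4)$ with the following property. For all large $m$, there are a bounded convex domain $\omega_0\subset\mathbb R^{2m}$ and $F\in C^\infty(\omega_0)$ such that:*

1. *$F$ and $V$ have positive definite Hessians and tend to $\infty$ at $\partial\omega_0$;*
2. *$V>0$ and $\nabla^2\log V\ge0$ outside a compact subset of $\omega_0$;*
3. *$N[F]\le(\frac14-\eta)m$.*

*Proof.* **Set-up.** For $x_1,x_2\in\mathbb R^m$ let $s_1=|x_1|^2$, $s_2=2|x_2|^2$ and $c_i=\sqrt{1-s_i}$. Let $\omega_0=\{s_1<1,\ s_2<1\}$, a product of two balls of different radii.

All our functions depend only on $(s_1,s_2)$. We regard them as functions on the rectangle $\mathcal R=\{y_1^2<1,\ 2y_2^2<1\}$, even in each variable, with $|y_i|=|x_i|$. The full Hessian of such a function $\Phi$ is the direct sum of its planar Hessian and the blocks $(\partial_i\Phi/y_i)I_{m-1}$. Each $\partial_i\Phi/y_i$ is an average of $\partial_i^2\Phi$. It therefore suffices to check positivity of Hessians, and to compute $N$, on $\mathcal R$. The Laplacian remains that of $\mathbb R^{2m}$:
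$$\Delta=\sum_{i=1}^2 i\,(2m\,\partial_{s_i}+4s_i\partial_{s_i}^2).$$

Let $W_m=w_m(s_1)+w_m(s_2)$ and $W=w(s_1)+w(s_2)$. Then
$$N[W]=\tfrac14-\tfrac12d^2,\qquad d=\big|(c_1,c_2)-(\tfrac12,\tfrac12)\big|. \tag{6.2}$$
We shall perturb $W$ so as to lower $N$ near $d=0$ while keeping the potential convex.

**The perturbation.** Put $\ell=2c_1-c_2-\frac12$. Fix a smooth nondecreasing function $\vartheta$ equal to $0$ on $(-\infty,\frac17]$ and to $1$ on $[\frac14,\infty)$. For small $\varepsilon>0$ choose $\chi\in C_c^\infty(-\frac14,\frac14)$ with
$$|\chi|+|\chi'|\le C\varepsilon,\qquad-C\varepsilon\le\chi''\le C,\qquad|\chi'''|\le C/\varepsilon,\qquad\chi''=1\text{ on }[-\varepsilon,\varepsilon].$$
To obtain $\chi$, take a fixed nonnegative bump function $b$ equal to $1$ on $[-1,1]$, integrate $b(t/\varepsilon)$ twice from $0$, and multiply by a fixed cutoff. Define
$$\Psi=\chi(\ell)\vartheta(c_2),\qquad\kappa=\varepsilon^{5/2},\qquad F=m\big((1+\kappa)W_m+\varepsilon^2\Psi\big).$$

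The function $\Psi$ is supported in the compact set $\mathcal K=\{c_1\ge\frac18,\ c_2\ge\frac18\}\subset\mathcal R$. On $\mathcal K$, with absolute implied constants,
$$\nabla\Psi=O(\varepsilon),\qquad\nabla^2\Psi=\chi''\vartheta\,\nabla\ell\otimes\nabla\ell+O(\varepsilon),\qquad\nabla^3\Psi=O(1/\varepsilon). \tag{6.3}$$
We first fix $\varepsilon$ small and then take $m$ large.

**Convexity of $V$.** Since $\frac1m\Delta W_m=3\lambda_m/m^2+|\nabla W_m|^2$,
$$\frac V{m^2}=\text{const}+\kappa(1+\kappa)|\nabla W_m|^2+\varepsilon^2\Big(2(1+\kappa)\nabla W_m\cdot\nabla\Psi-\frac{\Delta\Psi}m\Big)+\varepsilon^4|\nabla\Psi|^2 .$$
Each of $|\nabla W_m|^2$ and $|\nabla W|^2$ is a power series in $y_1^2$ plus one in $y_2^2$, with all nonconstant coefficients positive. Their Hessians are thus positive definite. This gives $\nabla^2V>0$ outside $\mathcal K$.

As $m\to\infty$, the coefficients of $2\nabla W_m\cdot\nabla-\frac1m\Delta$ converge smoothly on $\mathcal K$ to those of
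$$\sum_i i\,(8s_iw'(s_i)-2)\,\partial_{s_i}=\partial_{c_1}+2\partial_{c_2}.$$
This vector field annihilates $\ell$. So, up to a constant, $V/m^2$ converges in $C^2(\mathcal K)$ to
$$\kappa(1+\kappa)|\nabla W|^2+2\varepsilon^2\chi(\ell)\vartheta'(c_2)+2\kappa\varepsilon^2\nabla W\cdot\nabla\Psi+\varepsilon^4|\nabla\Psi|^2 .$$
The Hessian of the second term is $2\varepsilon^2\chi''\vartheta'\,\nabla\ell\otimes\nabla\ell+O(\varepsilon^3)$. This is at least $-C\varepsilon^3I$, because $\vartheta'\ge0$ and $\chi''\ge-C\varepsilon$. By (6.3), the Hessian of the whole sum is at least
$$(\kappa/C-C\varepsilon^3-C\kappa\varepsilon-C\varepsilon^4)I,$$
which is positive for small $\varepsilon$. Thus $\nabla^2V>0$ everywhere for large $m$.

**The bound on $N[F]$.** On $\mathcal K$, $F/m$ converges in $C^2$ to $\Phi=(1+\kappa)W+\varepsilon^2\Psi$, whose Hessian is positive definite for small $\varepsilon$. Put
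$$\xi=(\nabla^2W)^{-1}\nabla W=(c_1y_1,c_2y_2).$$
Then $\xi\cdot\nabla c_i=-s_i$, so $\xi\cdot\nabla\ell=s_2-2s_1$. Expanding the inverse Hessian and using (6.2) and (6.3),
$$N[\Phi]=\tfrac14-\tfrac12d^2-\varepsilon^2\chi''(\ell)\,\vartheta(c_2)\,(s_2-2s_1)^2+O(\varepsilon^{5/2}).$$

If $d\le\varepsilon/3$, then $|\ell|\le\varepsilon$, so $\chi''=\vartheta=1$, and $s_2-2s_1=-\frac34+O(\varepsilon)$. The third term then contributes at most $-\varepsilon^2/4$. If $d>\varepsilon/3$, the second term contributes at most $-\varepsilon^2/18$ and the third at most $C\varepsilon^3$. In both cases $N[\Phi]\le\frac14-\varepsilon^2/20$ for small $\varepsilon$.

Outside $\mathcal K$ we have $d\ge\frac38$ and $F/m=(1+\kappa)W_m$. Lemma 6.1 gives, uniformly there,
$$N[F]/m\le(1+\kappa)\big(\tfrac14-\tfrac9{128}\big)+o(1).$$
So for large $m$ we have $\nabla^2F>0$ everywhere, and property 3 holds with $\eta=\varepsilon^2/30$.

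**Boundary behaviour.** Clearly $F\to\infty$ at $\partial\omega_0$. Outside $\mathcal K$ we have $V=V_1(y_1)+V_2(y_2)$, where $V_i''>0$ and $V_i$ has double poles at the endpoints of its interval. Hence $V\to\infty$ at the boundary, and $V_i'^2/V_i''\sim\frac23V_i$ at the endpoints. So $N[V]\le\frac34V+C_m\le V$ near $\partial\omega_0$. By (2.1), this is property 2. ∎

### 6.3. Reduction to a polynomial

From now on, dots denote derivatives along a straight line. For lines in $\mathbb R^k$, the direction is denoted by $\xi$. The letters $c,C$ denote positive constants.

Let $M\ge1$. Call a pair $(\omega,f)$ *$M$-admissible* if:

- $\omega\subset\mathbb R^k$ is a bounded convex domain whose boundary is smooth with positive principal curvatures, and $f$ is smooth near $\overline\omega$;
- $f>0$ in $\omega$, while $f=0$, $\nabla f\ne0$ and $\Delta f>0$ on $\partial\omega$;
- $-\log f$ and $\Delta f/f$ have positive definite Hessians in $\omega$, and $N[-\log f]\le M$.

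Let $\rho$ be any smooth defining function of such an $\omega$, positive inside. Its Hessian is negative definite on the tangent spaces of $\partial\omega$. Therefore
$$\ddot\rho\le-c|\xi|^2+C\dot\rho^2\quad\text{near }\partial\omega. \tag{6.4}$$

**Lemma 6.3.** *For large $m$ and $M=(\frac14-\eta)m$, there is an $(M+1)$-admissible pair $(\omega,f)$ in $\mathbb R^{2m}$ with $f$ a polynomial.*

*Proof.* Take $F$ from Proposition 6.2. For small $\sigma>0$ put
$$f=e^{-F}-\sigma,\qquad\omega=\{f>0\},\qquad h=(1-\sigma e^F)^{-1}>1 .$$
Then $\Delta f=Ve^{-F}$, $\Delta f/f=hV$ and $\nabla(-\log f)=h\nabla F$. Since $M\ge1$,
$$\nabla^2(-\log f)=h\nabla^2F+h(h-1)\nabla F\otimes\nabla F\ge\frac{h^2}M\nabla F\otimes\nabla F .$$
Also $\nabla^2\log h=(h-1)(\nabla^2F+h\nabla F\otimes\nabla F)>0$. Outside the compact set in property 2, $\log(hV)$ therefore has positive definite Hessian, and so does $hV$. On that compact set, $hV\to V$ in $C^2$ as $\sigma\to0$. So $(\omega,f)$ is $M$-admissible for small $\sigma$.

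Now approximate $f$ in $C^4$ near $\overline\omega$ by a polynomial $\tilde f$. Let $\tilde\omega$ be the component of $\{\tilde f>0\}$ close to $\omega$. For a close approximation, the first two admissibility conditions persist, and (6.4) holds for $\tilde f$ with uniform constants. Near the boundary,
$$-(\log\tilde f)^{\cdot\cdot}\ge\frac{c|\xi|^2}{\tilde f}+(1-C\tilde f)\big((\log\tilde f)^{\cdot}\big)^2 .$$
Thus there is a collar of uniform width in which $N[-\log\tilde f]\le2$ and both $-\log\tilde f$ and $\log\Delta\tilde f-\log\tilde f$ have positive definite Hessians. On the remaining compact set, the third condition holds with $M+1$ by continuity. ∎

### 6.4. Lifting to a convex domain

**Proposition 6.4.** *If $(\omega,f)$ is $M$-admissible in $\mathbb R^k$ and $f$ is a polynomial, then some bounded convex $\Omega\subset\mathbb R^{k+1}$ satisfies $1/\alpha(\Omega)\le M+3$.*

*Proof.* **An exact solution.** Choose $\mu>0$ such that $g:=\frac12(\Delta f+\mu f)>0$ on $\overline\omega$. For a new small parameter $\varepsilon>0$ define
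$$U(x,t)=\sum_{j\ge0}\frac{(-1)^jt^{2j}}{(2j)!}\big(1+\varepsilon(\Delta+\mu)\big)^jf(x).$$
The operator acts on a finite-dimensional space of polynomials, so $U$ is entire in $(x,t,\varepsilon)$. It satisfies
$$U_{tt}+\varepsilon\Delta_xU+(1+\varepsilon\mu)U=0. \tag{6.5}$$

The function $\cos(t\sqrt{1+z})-\cos t+\frac z2t\sin t$ is $z^2t^2$ times an entire function. Hence, on $\overline\omega\times[-\frac\pi2,\frac\pi2]$,
$$U=f\cos t-\varepsilon g\,t\sin t\,(1+\varepsilon r),$$
where $r=r_\varepsilon(x,t)$ is bounded in $C^2$ uniformly in $\varepsilon$. For small $\varepsilon$, $U\le0$ on the boundary of this cylinder. Let $O$ be the component of $\{U>0\}$ containing $\omega\times\{0\}$. It lies in the open cylinder, and $U=0$ on $\partial O$.

We claim that, for small $\varepsilon$ and along every direction $(\xi,\tau)$,
$$-(\log U)^{\cdot\cdot}\ge\frac1{M+3}\big((\log U)^{\cdot}\big)^2\quad\text{in }O. \tag{6.6}$$
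We use the inequality
$$\sum a_i^2/M_i\ge\Big(\sum a_i\Big)^2\Big/\sum M_i\qquad(M_i>0). \tag{6.7}$$
Put $\rho=f/g$, a defining function of $\omega$. We first fix a small $\delta>0$ and then take $\varepsilon$ small.

**The region $\rho\le\delta$.** Here the constants are independent of $\delta$ and $\varepsilon$. Write
$$U=gY\cos t,\qquad Y=\rho-\varepsilon S,\qquad S=(1+\varepsilon r)T,\qquad T=t\tan t .$$
In this part of $O$ we have $0<Y\le\delta$ and $\varepsilon T\le2\delta$. Also $T''=2(1+T)\sec^2t\ge T$, and
$$T'^2\le4t^2\sec^4t=4(t^2+T^2)\sec^2t\le2TT'' .$$
Differentiating $S$ and using these bounds gives
$$\varepsilon\ddot S\ge\tfrac12\varepsilon T''\tau^2-C\varepsilon|\xi|^2,\qquad(\varepsilon\dot S)^2\le C\delta\,\varepsilon T''\tau^2+C\varepsilon^2|\xi|^2 .$$
Combine these with (6.4) and $\dot\rho^2\le2\dot Y^2+2(\varepsilon\dot S)^2$. For small $\delta$ and $\varepsilon$ we obtain $\ddot Y\le-c|\xi|^2+C\dot Y^2$. Consequently, for small $\delta$,
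$$-(\log gY)^{\cdot\cdot}\ge(1-C\delta)\frac{\dot Y^2}{Y^2}+\Big(\frac c\delta-C\Big)|\xi|^2\ge\frac12\frac{\dot Y^2}{Y^2}+\frac{\dot g^2}{g^2}.$$
Also $-(\log\cos t)^{\cdot\cdot}\ge((\log\cos t)^{\cdot})^2$. By (6.7), (6.6) holds here with $4$ in place of $M+3$. This suffices, since $M\ge1$.

**The region $\rho\ge\delta$.** Now $\delta$ is fixed, and the constants may depend on it. Write
$$U=fX,\qquad X=\cos t-\varepsilon Q,\qquad Q=\rho^{-1}\,t\sin t\,(1+\varepsilon r).$$
In this part of $O$, we have $0<X\le1$ and $Q$ is bounded in $C^2$.

If $|t|\le\pi/4$, then $X\ge\frac12$ and
$$\ddot X\le-\tau^2/\sqrt2+C\varepsilon(|\xi|^2+\tau^2)\le C\varepsilon|\xi|^2 .$$

If $|t|\ge\pi/4$, we use the convexity of the potential. The Hessian of $\rho^{-1}=\frac12(\Delta f/f+\mu)$ is uniformly positive on this region, so $\ddot Q\ge c|\xi|^2-C\tau^2$. From $\dot X=-\tau\sin t-\varepsilon\dot Q$ we get $\tau^2\le C\dot X^2+C\varepsilon^2|\xi|^2$. Therefore
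$$\ddot X\le-c\varepsilon|\xi|^2+C\varepsilon\tau^2\le C\varepsilon\dot X^2 .$$

In both cases,
$$-(\log X)^{\cdot\cdot}\ge\tfrac12(\dot X/X)^2-C\varepsilon|\xi|^2 .$$
On the other hand, admissibility and compactness give
$$-(\log f)^{\cdot\cdot}\ge\tfrac1{M+1}(\dot f/f)^2+c|\xi|^2 .$$
Adding these inequalities and using (6.7) proves (6.6).

**Convexity of $O$.** By (6.6), $U^{1/(M+3)}$ is concave on each segment contained in $O$. On such a segment, $U$ is at least the smaller of its endpoint values. Since $U=0$ on $\partial O$, the set of pairs of points joined by a segment in $O$ is closed in $O\times O$. It is also open and nonempty. As $O$ is connected, $O$ is convex.

Finally let $\Omega=\{(x,\sqrt\varepsilon\,t):(x,t)\in O\}$. By (6.5), $U(x,y/\sqrt\varepsilon)$ is a positive Dirichlet eigenfunction of $\Omega$, with eigenvalue $\mu+1/\varepsilon$. It is therefore a multiple of the ground state, and its power $1/(M+3)$ is concave. ∎

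### 6.5. Proof of Theorem C

For large odd $n=2m+1$, Lemma 6.3 and Proposition 6.4 give a bounded convex domain with $1/\alpha\le(\frac14-\eta)m+4$. For $n=2m+2$, take its product with an interval, which adds $1$ to $1/\alpha$. Thus, for all large $n$,
$$\frac1{\alpha(\Omega_n)}\le\Big(\frac18-\frac\eta2\Big)n+5 .$$
By Lemma 6.1, $1/\alpha(B^n)=(\frac18+o(1))n$. The theorem follows with $\eta_0=\eta$. ∎

## References

[AC] B. Andrews, J. Clutterbuck, *Proof of the fundamental gap conjecture*, J. Amer. Math. Soc. 24 (2011), 899–916.

[BL] H. J. Brascamp, E. H. Lieb, *On extensions of the Brunn–Minkowski and Prékopa–Leindler theorems, including inequalities for log concave functions, and with an application to the diffusion equation*, J. Funct. Anal. 22 (1976), 366–389.

[BMS] W. Borrelli, S. Mosconi, M. Squassina, *Uniqueness of the critical point for solutions of some p-Laplace equations in the plane*, Rend. Lincei Mat. Appl. 34 (2023), 61–88; arXiv:2201.12788.

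[CF] G. Crasta, I. Fragalà, *Power-logconcavity of the Laplacian ground state*, arXiv:2602.24093.

[GJ] D. Grieser, D. Jerison, *The size of the first eigenfunction of a convex planar domain*, J. Amer. Math. Soc. 11 (1998), 41–72.

[HNST] A. Henrot, C. Nitsch, P. Salani, C. Trombetti, *Optimal concavity of the torsion function*, arXiv:1701.05821.

[IST1] K. Ishige, P. Salani, A. Takatsu, *To logconcavity and beyond*, Commun. Contemp. Math. 22 (2020).

[IST2] K. Ishige, P. Salani, A. Takatsu, *Power concavity for elliptic and parabolic boundary value problems on rotationally symmetric domains*, arXiv:2002.10141.

[L] P. Lindqvist, *A note on the nonlinear Rayleigh quotient*, in: Analysis, Algebra, and Computers in Mathematical Research (Luleå, 1992), Dekker, 1994.

[QSW] L. Qin, J. Sun, K. Wang, *To 1/2-logconcavity and beyond: Geometric properties of Dirichlet eigenfunctions*, arXiv:2606.03684.

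[Sa] P. Salani, *A characterization of balls through optimal concavity for potential functions*, Proc. Amer. Math. Soc. 143 (2015), 173–183.

[Sp] R. Sperb, *Maximum Principles and Their Applications*, Academic Press, 1981.
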